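\documentclass{amsart}
\usepackage{amssymb,amsthm}

\title[Berkovich spaces over the integers]{On the homotopy type of Berkovich spaces over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G22, 03C64, 54C55}
\keywords{Homotopy, Berkovich spaces, hybrid spaces, o-minimality}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hyb}{\mathrm{hyb}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\mathfrak z}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
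\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\begin{abstract}
Let $X$ be a separated scheme of finite type over the ring of integers $\OO$ of a number field. Its Berkovich space $X^\an$ contains the complex, $p$-adic and trivially valued analytifications of $X$. We show that $X^\an$ has a basis of contractible open sets and the homotopy type of a finite simplicial complex. If $X$ is connected and smooth over $\OO$, then $X^\an$ is contractible. In particular the affine and projective Berkovich spaces over $\Z$ are contractible in every dimension. We also show that the hybrid space of a variety over a countable field deformation retracts onto its trivially valued fiber. For a projective variety over an archimedean field of this kind it is a mapping cylinder. The proofs compare these spaces, at each finite precision, with sets definable in the real exponential field.
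\end{abstract}

\maketitle

\section{Introduction}

Berkovich defined analytic spaces over an arbitrary Banach ring \cite{Be:90}, and in particular over $\Z$. The theory over $\Z$ has been developed by Poineau and by Lemanissier and Poineau (see \cite{Po:10,LePo:20}). The space $X^\an$ attached to a scheme $X$ over $\Z$ is fibered over a tree with one branch for each place of $\mathbb Q$. The fibers are complex varieties modulo conjugation, $p$-adic Berkovich spaces, and Berkovich spaces over trivially valued fields. The part over the archimedean branch is a ``hybrid space'', of the kind used to study degenerations of complex varieties \cite{Be:09,BoJo:17}.

The homotopy theory of each single fiber is well understood. Berkovich proved that smooth $p$-adic spaces are locally contractible \cite{Be:99}. Hrushovski and Loeser proved that the analytification of a quasi-projective variety over any non-archimedean field is locally contractible and has finite homotopy type (\cite{HrLo:16}, see \cite{Du:13} for a survey). Less is known about the total space. It is locally path connected by \cite{LePo:20}. The cohomology of a hybrid space over $\C$ is that of its trivially valued fiber by \cite{Be:09}. The closest work to ours is that of Lemanissier and Stevenson \cite{LeSt:19}. They prove contractibility for the affine line over a ring of integers, for the hybrid spaces of the line and of smooth projective curves over a countable archimedean field, and for affine spaces over a non-archimedean hybrid field or a discrete valuation ring. As far as we know, it has remained open whether the theorems of Hrushovski and Loeser hold over $\Z$, and even whether the affine plane over $\Z$ is contractible.

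We answer both questions. For every separated scheme $X$ of finite type over a ring of integers $\OO$, the space $X^\an$ has a basis of contractible open sets (Theorem \ref{local}) and the homotopy type of a finite simplicial complex (Theorem \ref{global}). There is no restriction on the dimension, the singularities or the reduction of $X$. For projective $X$ we describe the homotopy type in terms of finitely many fibers. If $X$ is connected and smooth over $\OO$, then $X^\an$ is contractible (Theorem \ref{smooth}). Along the way we show that the hybrid space of any variety over a countable field deformation retracts onto its trivially valued fiber (Theorem \ref{hybrid}). Countability cannot be omitted, by \cite{LeSt:19}.

Our approach has points in common with the method of Berarducci and Mamino \cite[\S 4]{BeMa:09}, extended to higher homotopy groups in \cite{AcBe:18}. They compare a set definable in an o-minimal structure with a compact quotient of it, whose fibers are decreasing intersections of definably simply connected sets. A definable path does not project to a path, so they cut it into pieces which are small for a given cover and replace the pieces one at a time. The resulting comparison holds over every open subset of the quotient. We cannot quote their theorem, since it assumes that the quotient is locally simply connected, but we use a similar subdivision argument (Lemma \ref{small}). We have to overcome two obstacles.

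The first obstacle appears on a single branch. A point $z$ of a fiber determines a path $\e\mapsto z^\e$, which has a limit in the trivially valued fiber, but the limit is not continuous in $z$. However, at any fixed precision the branch can be replaced by a family of sets definable in $\R_{\exp}$. We follow a trivialization of this family for a while, then increase the precision and continue. The pieces are small enough for the process to converge (Theorem \ref{collar}). Infinite concatenations of this sort are familiar from controlled topology \cite{Qu:79}.

The second obstacle is that a neighbourhood of the center of the tree contains almost all branches entirely. We therefore need deformations along the branches whose size tends to zero with the prime. We prove a comparison theorem over every open set of values of finitely many functions, valid at almost all primes (Proposition \ref{good}), and obtain small deformations from it by subdivision. Here we adapt a homotopy of Berkovich and Thuillier \cite{Be:99,Th:07} and descend along a resolution of singularities. A similar descent, due to Thuillier, is announced in \cite{Du:13}.

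The main theorem of \cite{HrLo:16} is used throughout. Like that theorem, our results concern spaces which come from schemes. We make no claim about analytic spaces over $\Z$ which are not locally algebraic.

\section{Topological notions}

All spaces are separable and metrizable, and polyhedra are compact. An inclusion $A\subset B$ is a {\bf weak equivalence} if it is a weak homotopy equivalence. Equivalently, every map $(P,P')\to(B,A)$ from a polyhedral pair is homotopic, relative to $P'$, to a map into $A$. It suffices to find such a homotopy through maps of pairs. The {\bf tracks} of a homotopy $H$ are the paths $t\mapsto H(x,t)$. We write {\bf ANR} for absolute neighbourhood retract.

\begin{fact}[\cite{Hu:65,We:77}]\label{anr}
\begin{enumerate}
\item A finite-dimensional space with a basis of weakly contractible open sets is an ANR.
\item Being an ANR is a local property. It passes to open subsets, to retracts, and to unions of two closed ANRs which meet in an ANR.
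\item An ANR has the homotopy type of a CW complex, and a compact ANR that of a finite simplicial complex.
\item If an ANR $A$ is closed in an ANR $B$, the inclusion is a cofibration. If it is also a weak equivalence, then $A$ is a strong deformation retract of $B$.
\item A compact contractible subset of an ANR $B$ has a neighbourhood whose inclusion in $B$ is null-homotopic.
\end{enumerate}
\end{fact}

By (2) and (3), the basic open sets in (1) are in fact contractible.

\begin{fact}[{\cite[\S 4.G, \S 4.K]{Ha:02}, \cite[\S 7.5]{Br:06}}]\label{glue}
\begin{enumerate}
\item A space $B$ with a finite open cover is homotopy equivalent to the homotopy colimit of the intersections $W$ of members of the cover. If $A\cap W\subset W$ is a weak equivalence for all these $W$, then so is $A\subset B$.
\item A map between two diagrams $Y\leftarrow E\to Z$, in which the left arrows are closed cofibrations, induces a homotopy equivalence of the pushouts if it is a homotopy equivalence on each term.
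\end{enumerate}
\end{fact}

The next lemma is the subdivision argument of \cite{Sm:57,BeMa:09} in the form which we need.

\begin{lemma}\label{small}
Let $A\subset B$ and let $\tau\colon B\to\R^m$ be continuous. Suppose that $A\cap\tau^{-1}(O)\subset\tau^{-1}(O)$ is a weak equivalence for every open $O\subset\R^m$. Given $\eta>0$, every map $f\colon(P,P')\to(B,A)$ from a polyhedral pair can be deformed into $A$, relative to $P'$, so that the image under $\tau$ of each track has diameter at most $3\eta$.
\end{lemma}

\begin{proof}
Subdivide $P$ so that $\tau f(\sigma)$ has diameter at most $\eta$ for each simplex $\sigma$. Let $O_\sigma$ be the open $\eta$-neighbourhood of $\tau f(\sigma)$. We define the homotopy on $\sigma$, with values in $\tau^{-1}(O_\sigma)$, by induction on $\dim\sigma$. On the simplices of $P'$ it is constant. For any other $\sigma$, it is already defined on the boundary, and it has values in $\tau^{-1}(O_\sigma)$ there because $O_{\sigma'}\subset O_\sigma$ for each face $\sigma'$. The hypothesis for $O_\sigma$ extends it to a homotopy of $f|_\sigma$ ending in $A$.
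\end{proof}

\section{Berkovich spaces and definability}\label{setup}

Let $K$ be a number field with ring of integers $\OO$. Schemes are separated and of finite type over their base. If $X=\Spec A$ is an affine $\OO$-scheme, $X^\an$ is the set of multiplicative seminorms $a\mapsto|a(x)|$ on $A$, with the topology of pointwise convergence. In general $X^\an$ is obtained by gluing along open sets. It is locally compact, and it is compact when $X$ is projective. For these facts and the following description see \cite{Be:90,Po:10,LePo:20}.

The restriction of a point of $X^\an$ to $\OO$ has the form $|\cdot|_v^\e$ for a place $v$ of $K$. Here $\e\in[0,1]$ if $v$ is archimedean and $\e\in[0,\infty]$ if $v$ is finite. The value $\e=0$ gives the trivial absolute value of $K$. The value $\e=\infty$ gives that of the residue field $k_v$. The {\bf branch} $X_v$ is the closed set of points lying over some $|\cdot|_v^\e$. Distinct branches meet exactly in the {\bf central fiber} $X_0=\{\e=0\}$, and each $X_v\setminus X_0$ is open in $X^\an$. For finite $v$, the {\bf end fiber} $X_{v,\infty}$ is the part of $X_v$ where $\e=\infty$. Thus $X_0$ and $X_{v,\infty}$ are the Berkovich spaces of $X_K$ and $X_{k_v}$ for the trivial absolute values.

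Let $L_v$ be the fiber at $\e=1$. It is $X_{K_v}^\an$ for finite $v$, and otherwise it is $X(\C)$ or its quotient by conjugation. The map $(z,\e)\mapsto z^\e$ identifies the part of $X_v$ where $0<\e<\infty$ with the product of $L_v$ and an interval. The {\bf scaling} $(x,t)\mapsto x^t$ is continuous on $X^\an\times(0,1]$ and preserves $X_0$ and every branch.

Now let $k$ be a countable field with a non-trivial absolute value and let $X$ be a $k$-scheme. The {\bf hybrid space} $X^\hyb$ is defined in the same way, using the seminorms which restrict on $k$ to $|\cdot|^\e$ for some $\e\in[0,1]$. Its central fiber is written $X^\triv$. Its complement is again the product of the fiber at $\e=1$ with $(0,1]$.

Suppose that $X$ is closed in $\PP^n$, over $\OO$ or over $k$. A form $f$ of degree $r\geq0$ with coefficients in the base ring gives a continuous function
\[
\|f\|(x)=|f(x)|/\max_i|T_i(x)|^r.
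\]
We enumerate these functions as $\varphi_1,\varphi_2,\dots$ and put $\tau_m=(\varphi_1,\dots,\varphi_m)$. They separate points, so the topology is induced by the metric
\begin{equation}\label{metric}
d(x,y)=\sup_i\,2^{-i}\min\{1,|\varphi_i(x)-\varphi_i(y)|\}.
\end{equation}
The fibers have covering dimension at most $2n$ (see \cite[\S 3.2]{Be:90} for the non-archimedean ones). The whole space is a countable union of fibers and of products of fibers with compact intervals, so it has dimension at most $2n+1$ by the sum theorem.

By {\bf definable} we mean definable with parameters in $\R_{\exp}$, which is o-minimal by \cite{Wi:96}.

\begin{fact}[{\cite[Chapter 9]{vdD:98}}]\label{hardt}
Let $S\to B$ be a continuous definable map and let $S_1,\dots,S_r\subset S$ be definable. Then $B$ has a finite definable partition such that, over each piece, the map has a topological trivialization respecting all the $S_i$.
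\end{fact}

\begin{lemma}\label{monotone}
Let $(S_t)$ be an increasing family of subsets of $\R^N$ which is topologically trivial over an interval $[a,b]$. Then $S_a\subset S_b$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
A trivialization gives homeomorphisms $S_a\to S_t\subset S_b$ which start at the identity and vary continuously with $t$. So the inclusion is homotopic to a homeomorphism.
\end{proof}

\begin{fact}[{\cite[Theorems 11.1.1 and 14.2.1]{HrLo:16}}]\label{hl}
Let $W\subset\PP^n$ be a closed subscheme over a complete non-archimedean field, possibly trivially valued, and let $f_1,\dots,f_m$ be forms. There is a strong deformation retraction $h$ of $W^\an$ onto a subspace $\Sigma$, with final map $\rho$, such that:
\begin{enumerate}
\item $\rho$ and the functions $\|f_i\|$ are constant along the tracks of $h$;
\item $\Sigma$ can be identified with a compact definable set on which the $\|f_i\|$ are definable;
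\item each fiber of $\rho$ is given by a real semialgebraic condition on finitely many functions $\|f\|$.
\end{enumerate}
In particular $W^\an$ has a basis of contractible open sets.
\end{fact}

Points (2) and (3) express the definability assertions of \cite[Theorem 11.1.1]{HrLo:16} in multiplicative notation. The space $\Sigma$ is the quotient of a piecewise monomial subset of some $[0,\infty)^N$ by a finite group of permutations of the coordinates, and the $\|f_i\|$ are piecewise monomial on that subset. The retraction is induced by a map definable in the theory of algebraically closed valued fields, so (3) follows by quantifier elimination.

\begin{lemma}\label{basis}
Let $X$ be projective and let $F$ be a central fiber or an end fiber. Let $\Omega$ be a neighbourhood of a point $x$ in $F$. There are $m$ and a continuous definable $\gamma\colon\R^m\to[0,\infty)$ such that $g=\gamma\circ\tau_m$ satisfies
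\[
x\in F\cap\{g=0\}\subset\Omega,
\]
and $F\cap\{g<s\}$ is contractible for all small $s>0$.
\end{lemma}

\begin{proof}
Apply Fact \ref{hl} to $F$ and $\tau_j$, and let $C=\rho^{-1}(\rho(x))$. This set is compact and contractible, and $\tau_j$ is constant on it. So $C\subset\Omega$ if $j$ is large. Every function $\|f\|$ on $F$ is the restriction of some $\varphi_i$, as we can clear denominators or lift coefficients. Hence $C=F\cap\tau_m^{-1}(Q')$ for some $m$ and some semialgebraic $Q'$.

Apply Fact \ref{hl} again, this time to $\tau_m$, and let $\Sigma$ be the resulting definable set. Then $Q=\tau_m(C)=Q'\cap\tau_m(\Sigma)$ is compact and definable. Let $\gamma$ be the distance to $Q$. The sets $F_s=F\cap\{g<s\}$ form a basis of neighbourhoods of $C$, and $F_s$ deformation retracts onto $\Sigma\cap F_s$. By Fact \ref{hardt} and Lemma \ref{monotone}, the inclusion $F_{s'}\subset F_s$ is a homotopy equivalence whenever $0<s'<s$ and $s$ is small. For small $s'$ it is null-homotopic by Fact \ref{anr}(5). So $F_s$ is contractible.
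\end{proof}

\section{Topological consequences of o-minimality}

We now study how a branch approaches the central fiber or the end fiber. Only the following properties matter.

\begin{assumption}\label{ass}
Let $T$ be a compact space with continuous functions $\varphi_1,\varphi_2,\dots$ which separate points, and define $\tau_m$ and $d$ as above. Let $\ell\colon T\to[0,1]$ be continuous, and put $T_0=\{\ell=0\}$ and $T^*=\{\ell>0\}$. We assume:
\begin{enumerate}
\item $T^*$ is homeomorphic over $(0,1]$ to a product $L\times(0,1]$.
\item For each $m$ there is a strong deformation retraction $h^m$ of $T^*$, preserving $\ell$ and $\tau_m$, onto a subspace $\Sigma_m$. This subspace can be identified with a definable set on which $\ell$ and $\tau_m$ are definable.
\end{enumerate}
\end{assumption}

\begin{example}\label{ex}
For projective $X$, the following spaces satisfy Assumption \ref{ass}:
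\begin{enumerate}
\item $X^\hyb$, with $\ell=\e$;
\item the part of $X_v$ where $\e\leq1$, with $\ell=\e$;
\item for finite $v$, the part of $X_v$ where $\e\geq1$, with $\ell=1/\e$.
\end{enumerate}
In the archimedean cases we can take $\Sigma_m=T^*$.
\end{example}

\begin{proof}
Let $L$ be the fiber at $\e=1$. We have $\varphi_i(z^\e)=\varphi_i(z)^\e$, and the function $(y,\e)\mapsto y^\e$ is definable. In the archimedean cases $L$ is a semialgebraic set on which each $\varphi_i$ is definable. In the other cases apply Fact \ref{hl} to $L$ and $\tau_m$, and take the product with $(0,1]$.
\end{proof}

\begin{theorem}\label{collar}
Let $T$ satisfy Assumption \ref{ass}.
\begin{enumerate}
\item $T_0$ is a strong deformation retract of $T$.
\item If $\Sigma_m=T^*$ for all $m$, then $T$ is homeomorphic over $[0,1]$ to the mapping cylinder of a continuous map $L\to T_0$.
\item Let $g=\gamma\circ\tau_m$ with $\gamma\colon\R^m\to\R$ continuous and definable, and put $U(s,\delta)=\{g<s,\ \ell<\delta\}$. For each $s$ outside a finite set, the inclusion $T_0\cap\{g<s\}\subset U(s,\delta)$ is a weak equivalence for all small $\delta>0$.
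\end{enumerate}
\end{theorem}

\begin{proof}
For each $m$, partition the bounded set $\tau_m(T)$ by finitely many half-open cubes of side $2^{-m}$. We call their preimages in $T$ the {\bf $m$-pieces}. By \eqref{metric} they have diameter at most $2^{-m}$. By Fact \ref{hardt} there is $\delta_m\in(0,1)$ such that $\ell|_{\Sigma_m}$ has a trivialization over $(0,\delta_m]$ which respects the $m$-pieces. We may assume that $\delta_m$ decreases strictly to $0$.

\begin{claim}\label{slab}
There is a strong deformation retraction of $\{\ell\leq\delta_m\}$ onto $\{\ell\leq\delta_{m+1}\}$ whose tracks have diameter at most $2^{1-m}$.
\end{claim}

\begin{proof}[Proof of Claim]
Since $L$ is compact, there is $b\in(\delta_{m+1},\delta_m)$ such that every segment $\{z\}\times[\delta_{m+1},b]$ of the product $T^*$ has diameter at most $2^{-m}$. Choose a continuous $\lambda\colon[0,1]\to[0,1]$ which is $0$ on $[0,\delta_{m+1}]$ and $1$ on $[b,1]$. We perform three deformations in turn.

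First move each $x\in T^*$ along $h^m$ up to time $\lambda(\ell(x))$. The image now lies in $\{\ell\leq b\}\cup(\Sigma_m\cap\{b\leq\ell\leq\delta_m\})$. Next slide the second of these two closed sets down to level $b$ along the chosen trivialization, and keep the first fixed. The two rules agree at level $b$. Finally slide $\{\delta_{m+1}\leq\ell\leq b\}$ down to level $\delta_{m+1}$ along the product structure.

Nothing in $\{\ell\leq\delta_{m+1}\}$ moves. The first two deformations keep each point in its $m$-piece, and the third has tracks of diameter at most $2^{-m}$.
\end{proof}

To prove (1), first retract $T$ onto $\{\ell\leq\delta_1\}$ by the product structure, during the time interval $[0,1/2]$. Then run the $m$-th deformation of Claim \ref{slab} during $[1-2^{-m},1-2^{-m-1}]$. The bounds on the tracks are summable, so the maps converge uniformly as time tends to $1$. The limit takes values in $T_0$, and $T_0$ is fixed throughout.

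For (2), patch the product structure over $[\delta_1,1]$ with the $m$-th trivialization over $[\delta_{m+1},\delta_m]$, for all $m$. This gives a homeomorphism $\Psi\colon L\times(0,1]\to T^*$ such that $\Psi(\{z\}\times[\delta_{m+1},\delta_m])$ lies in an $m$-piece. So $\Psi(\cdot,t)$ converges uniformly, as $t\to0$, to a map $\psi\colon L\to T_0$. We obtain a continuous bijection from the mapping cylinder of $\psi$ to $T$. It is a homeomorphism by compactness.

For (3) we need a second claim.

\begin{claim}\label{stable}
For each $s$ outside a finite set there is $\theta>0$ such that $U(s',\delta')\subset U(s',\delta)$ is a weak equivalence whenever $|s'-s|<\theta$ and $0<\delta'<\delta<\theta$.
\end{claim}

\begin{proof}[Proof of Claim]
The family $\Sigma_m\cap U(s,\delta)$ is definable. By Fact \ref{hardt} it is trivial over each cell of a cell decomposition of the half-plane $\delta>0$. For all but finitely many $s$, a single cell contains a rectangle $(s-\theta,s+\theta)\times(0,\theta)$. By Lemma \ref{monotone} the inclusion in the claim is a homotopy equivalence after intersection with $\Sigma_m$. Since $h^m$ preserves $g$ and $\ell$, it is also one after intersection with $T^*$. Now apply Fact \ref{glue}(1) to the cover of $U(s',\delta)$ by $U(s',\delta')$ and $U(s',\delta)\cap T^*$.
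\end{proof}

Fix such $s$ and $\theta$, and let $\delta<\theta$. Let $f\colon P\to U(s,\delta)$ be a map from a polyhedron which sends a subpolyhedron $P'$ into $T_0$. By compactness its image lies in $U(s',\delta)$ for some $s'\in(s-\theta,s)$. The deformation in (1) is uniformly continuous and fixes $T_0$. So, for small $\delta'$, its tracks starting in $U(s',\delta')$ remain in $U(s,\delta)$. Deform $f$ into $U(s',\delta')$ relative to $P'$ by Claim \ref{stable}, and then into $T_0$ by (1). This proves (3).
\end{proof}

\begin{corollary}\label{branch}
Each space in Example \ref{ex} has a basis of contractible open sets. For every $\OO$-scheme $X$ and every place $v$, the branch $X_v$ has such a basis and is an ANR.
\end{corollary}

\begin{proof}
On $T^*=L\times(0,1]$ we use Fact \ref{hl}, or a triangulation of $L$. Let $\Omega$ be an open neighbourhood in $T$ of $x\in T_0$, and take $g$ from Lemma \ref{basis}. By compactness $U(s,\delta)\subset\Omega$ for small $s$ and $\delta$. By Theorem \ref{collar}(3) we can choose $s$, and then $\delta$, so that $U(s,\delta)$ is weakly contractible. Fact \ref{anr} gives the first assertion.

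The second assertion is local. An affine scheme is open in a projective one, so we may assume that $X$ is projective. Then each point of $X_v$ has an open neighbourhood which is open in one of the spaces $T$, or in the product of $L_v$ with an interval.
\end{proof}

\section{Hybrid spaces}

\begin{theorem}\label{hybrid}
Let $k$ be a countable field with a non-trivial absolute value, and let $X$ be a separated $k$-scheme of finite type.
\begin{enumerate}
\item $X^\hyb$ has a basis of contractible open sets.
\item $X^\triv$ is a strong deformation retract of $X^\hyb$.
\item If $k$ is archimedean and $X$ is projective, then $X^\hyb$ is homeomorphic to the mapping cylinder of a continuous map from its fiber at $\e=1$ to $X^\triv$.
\end{enumerate}
\end{theorem}

\begin{proof}
Point (1) is local and follows from Corollary \ref{branch}. Point (3) is Theorem \ref{collar}(2).

Both spaces in (2) are ANRs, so it suffices to show that the inclusion is a weak equivalence. By Fact \ref{glue}(1) we may assume that $X$ is affine, with coordinates $T_1,\dots,T_n$ and projective closure $\overline X$. Let $C$ be the compact subset of $X^\triv$ where all $|T_i|\leq1$. The deformation of $\overline X^\hyb$ given by Theorem \ref{collar}(1) fixes $C$. Hence $C$ has a neighbourhood $N$ whose tracks remain in the open set $X^\hyb$.

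The compact sets $\{\e\leq\eta,\ \max_i|T_i|\leq1+\eta\}$ decrease to $C$ as $\eta\to0$. So scaling carries any compact subset of $X^\hyb$ into $N$. Scaling followed by the above deformation moves it into $X^\triv$, and both steps preserve $X^\triv$.
\end{proof}

\section{Primes of good reduction}

In this section we deform a whole branch into the central fiber without changing the values of prescribed functions.

Let $v$ be a finite place, let $V$ be the localization of $\OO$ at $v$, and let $\varpi$ be a uniformizer. For an $\OO$-scheme $Y$, the branch $Y_v$ depends only on $Y_V$. We say that $x\in Y_v$ is {\bf bounded} on an affine open set $\Spec A\subset Y_V$ if it is given by a seminorm on $A$ with values at most $1$. Its {\bf center} is then the prime ideal $\{a:|a(x)|<1\}$, and $x$ is bounded on every affine neighbourhood of its center. For an ideal $I\subset A$ we put $|I(x)|=\max_{a\in I}|a(x)|$. This can be computed on generators, or after localization at the center.

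The points bounded on $\Spec A$ form a compact set. Let $Y_v^\circ$ be the union of these sets over a finite affine cover. If $Y$ is projective, then $Y_v^\circ=Y_v$ by the valuative criterion.

\begin{lemma}\label{inflate}
Suppose that $Y_V$ is smooth over $V$, and let $D\subset Y_V$ be a relative strict normal crossings divisor. There is a homotopy $(x,s)\mapsto x_s$ on $Y_v^\circ$, with $s\in[0,2]$ and $x_0=x$, such that:
\begin{enumerate}
\item $x_2\in Y_0$, and if $x\in Y_0$ then $x_s\in Y_0$ for all $s$.
\item If $x$ is bounded on $\Spec A$, then so is $x_s$. If moreover $a\in A$ is a unit times a monomial in equations of components of $D$, then $|a(x_s)|=|a(x)|$.
\item If $D$ is empty and $Y_V$ is connected, then $x_2$ does not depend on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $Y_V$ by finitely many charts $\Spec A$ with \'etale coordinates $t_1,\dots,t_n$ such that $D=\{t_1\cdots t_n=0\}$. Some of the $t_i$ may be units. By \'etaleness there is a unique homomorphism of $V$-algebras
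\[
A\to A[[u_1,\dots,u_n]],\qquad a\mapsto\sum_\nu\theta_\nu(a)u^\nu,
\]
which is the identity modulo $u$ and sends $t_i$ to $t_i(1+u_i)$. Here $\theta_\nu=t^\nu\partial_\nu$, where $\partial_\nu$ is a Hasse derivative. The $\theta_\nu$ with $|\nu|\leq j$ span the module of logarithmic differential operators of order at most $j$, which does not depend on the coordinates. So neither does the ideal
\[
J_j(a)=(\theta_\nu(a):|\nu|\leq j).
\]
These ideals increase with $j$ and become equal to an ideal $J(a)$, which is stable under all the $\theta_\nu$. For $x$ bounded on the chart and $s\in[0,1]$ we define, with $0^0=1$,
\begin{align}
|a(x_s)|&=\max_j\ s^j\,|J_j(a)(x)|,\label{first}\\
|a(x_{1+s})|&=\max_j\ s^j\,|(J(a):\varpi^j)(x)|.\label{second}
\end{align}
Both chains of ideals become constant, so for each $a$ finitely many terms suffice. Hence the expressions are continuous in $(x,s)$. They agree at time $1$, and they are compatible with shrinking the chart and changing coordinates.

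We must check that they define multiplicative seminorms. For $s<1$, the value \eqref{first} is the Gauss norm of radius $s$ of the series $\sum\theta_\nu(a)(x)u^\nu$. The case $s=1$ follows by continuity.

For \eqref{second}, let $B$ be the local ring at the center of $x$. Let $z_1,\dots,z_r$ be those among $\varpi,t_1,\dots,t_n$ which are not units of $B$, and let $\z$ be the ideal which they generate. They are part of a regular system of parameters. The quotient $B/\z$ is a local ring of a smooth variety over $K$ or $k_v$, with the remaining $t_i$ as \'etale coordinates.

\begin{claim}\label{monomial}
Each $a\in A$ can be written in $B$ as a finite sum $\sum_{\mu\in M}c_\mu z^\mu$, where $c_\mu\notin\z$ and none of the monomials divides another. Moreover $J(a)B=(z^\mu:\mu\in M)$.
\end{claim}

\begin{proof}[Proof of Claim]
Expand $a$ as a $\z$-adically convergent sum $\sum c_\mu z^\mu$ in which each $c_\mu$ is zero or lies outside $\z$. Let $M$ be the finite set of minimal exponents which occur, and put $I=(z^\mu:\mu\in M)$. By Krull's intersection theorem $a-\sum_{\mu\in M}c_\mu z^\mu\in\z I$. Changing the $c_\mu$ modulo $\z$ gives the required expression.

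Monomial ideals are stable under the $\theta_\nu$, so $J(a)B\subset I$ and the $\theta_\nu$ act on $I/\z I$. Let $N$ be the image of $J(a)B$ in this quotient. Write $\mu'$ for $\mu$ with the exponent of $\varpi$ deleted. If $\nu$ involves only coordinates $t_i\in\z$, then
\[
\theta_\nu(a)\equiv\sum_{\mu\in M}\binom{\mu'}{\nu}c_\mu z^\mu\pmod{\z I}.
\]
The exponents $\mu'$ are distinct, because none of the monomials divides another. So the polynomials $(1+u)^{\mu'}$ are linearly independent over any field. It follows that $c_\mu z^\mu\in N$ for each $\mu\in M$.

If $\nu$ involves only the other coordinates, then $\theta_\nu(cz^\mu)=\theta_\nu(c)z^\mu$. Thus $\{c\in B/\z:cz^\mu\in N\}$ is a non-zero ideal stable under all Hasse derivatives. It is the unit ideal, since a non-zero germ on a smooth variety has a non-zero Taylor series. So $N=I/\z I$, and Nakayama's lemma gives $J(a)B=I$.
\end{proof}

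By Claim \ref{monomial}, the ideal $(J(a):\varpi^j)B$ is generated by the monomials $z^\mu$, $\mu\in M$, with the exponent of $\varpi$ lowered by $j$ but not below $0$. Therefore
\begin{equation}\label{weights}
|a(x_{1+s})|=\max_{\mu\in M}w^\mu,
\end{equation}
where the weight $w_i$ is $\max\{|\varpi(x)|,s\}$ if $z_i=\varpi$, and $|z_i(x)|$ otherwise. For $w\in(0,1)^r$ this is the usual monomial absolute value on $B$. It is multiplicative because the graded ring of the weighted filtration is a polynomial ring over the domain $B/\z$. By continuity in $w$, formula \eqref{weights} gives a multiplicative seminorm for all $w\in[0,1]^r$.

So we have compatible homotopies on finitely many compact sets which cover $Y_v^\circ$, and they glue. The value $|\varpi|$ is constant during the first half, and equals $\max\{|\varpi(x)|,s\}$ at time $1+s$. This gives (1). For (2), take a chart inside $\Spec A$ around the center, and note that $J_j(a)=(a)=((a):\varpi^j)$ for the functions $a$ in question. In the situation of (3), formula \eqref{weights} shows that $x_2$ is the trivial absolute value on the function field.
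\end{proof}

\begin{proposition}\label{good}
Let $X$ be a projective $\OO$-scheme with a morphism to $\PP^n$. Let $f_1,\dots,f_m$ be forms over $\OO$, and put $\tau=(\|f_1\|,\dots,\|f_m\|)\colon X^\an\to\R^m$. There is a finite set of places outside which
\[
X_0\cap\tau^{-1}(O)\subset X_v\cap\tau^{-1}(O)
\]
is a homotopy equivalence for every open set $O\subset\R^m$.
\end{proposition}

\begin{proof}
We may assume that $X$ is reduced, and we use induction on $\dim X_K$. If $X_K$ is empty, then so is $X_v$ for almost all $v$.

Otherwise resolution of singularities \cite{Hi:64} gives a projective birational morphism $Y_K\to X_K$, with $Y_K$ smooth, and a strict normal crossings divisor $D_K\subset Y_K$ with the following property. On each component of $Y_K$, each $f_i$ either vanishes identically or vanishes only within $D_K$. Choose a nowhere dense closed set $Z_K\subset X_K$, with nowhere dense preimage, outside which the morphism is an isomorphism. Extend the morphism to a projective morphism $Y\to X$. Let $Z$ and $D$ be the closures of $Z_K$ and $D_K$, and let $E\subset Y$ be the preimage of $Z$.

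For almost all finite $v$ the following holds over $V$. The scheme $Y$ is smooth and $D$ has relative strict normal crossings. Each $f_i$ is locally zero or a unit times a monomial in equations of components of $D$. The morphism $Y\setminus E\to X\setminus Z$ is an isomorphism. By induction we may also assume that the conclusion holds at $v$ for $Z$ and $E$.

The homotopy of Lemma \ref{inflate} on $Y_v$ preserves $\tau$. Indeed, if the coordinate $T_j$ does not vanish on a chart, then $\|f_i\|=|f_i/T_j^{\deg f_i}|$ at all points bounded on that chart. The homotopy also preserves $Y_0$ and ends in $Y_0$. So the conclusion holds for $Y$.

The map $Y_v\cup_{E_v}Z_v\to X_v$ is a continuous bijection from a compact space, hence a homeomorphism. The same is true for the central fibers, and both pushout descriptions remain valid over the open set $\tau^{-1}(O)$. All the terms are ANRs by Corollary \ref{branch} and Fact \ref{hl}. Hence the maps induced by $E\subset Y$ are closed cofibrations, and Fact \ref{glue}(2) applies.
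\end{proof}

\section{Local contractibility}

We can now remove infinitely many branches at once. For $U\subset X^\an$ we write $U_0=U\cap X_0$ and $U_v=U\cap X_v$.

\begin{lemma}\label{all}
Let $X$ be projective and let $U\subset X^\an$ be open. Let $S$ be a set of places such that $U_0\subset U_v$ is a weak equivalence for every $v\notin S$. Then $U_0\cup\bigcup_{v\in S}U_v\subset U$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $f\colon P\to U$ be a map from a polyhedron. The sets $W_v=f^{-1}(X_v\setminus X_0)$ are open and pairwise disjoint. For each $v\notin S$ we construct a homotopy of $f$ in $U$ which is constant outside $W_v$ and carries $W_v$ into $X_0$.

By Proposition \ref{good} we can assign to almost every $v$ an integer $m(v)$ for which the conclusion of that proposition holds at $v$ with $\tau=\tau_{m(v)}$. We can do so in such a way that $m(v)$ exceeds any given bound for almost all $v$. Call $v$ {\bf large} if $m(v)$ is defined and $2^{1-m(v)}$ is less than the distance from $f(P)$ to the complement of $U$. Almost all places are large.

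Step 1. Multiply the time in Theorem \ref{collar}(1) by a cutoff function which equals $1$ near $X_0$. This gives a deformation of $X_v$ which fixes $X_0$ and carries an open neighbourhood $N$ of $X_0$ in $X_v$ into $X_0$. Its tracks are as small as we wish if the cutoff is supported close to $X_0$. Extend it by the identity on the other branches and apply it to $f$. We require that the tracks stay in $U$, and that they have diameter at most $2^{-m(v)}$ if $v$ is large. Let $f'$ be the resulting map.

Step 2. Choose a subpolyhedron $P_v\subset W_v$ whose interior contains the compact set $f^{-1}(X_v\setminus N)$. The map $f'$ sends $P_v$ into $U_v$. It sends both $W_v\setminus P_v$ and the frontier of $P_v$ into $U_0$. We deform $f'|_{P_v}$ into $X_0$ relative to this frontier. If $v$ is not large, the hypothesis allows us to do so inside $U_v$. If $v$ is large, Lemma \ref{small} and \eqref{metric} allow us to do so with tracks of diameter at most $2^{-m(v)}$. The tracks of the two steps together then stay in $U$, by the definition of large.

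Now perform the homotopies for all $v\notin S$ simultaneously. They move disjoint sets, and the diameters of their tracks tend to zero. So the result is a uniform limit of continuous homotopies, and is continuous. It is constant on the preimage of $U_0\cup\bigcup_{v\in S}U_v$ and ends in that set.
\end{proof}

\begin{theorem}\label{local}
Let $X$ be a separated scheme of finite type over $\OO$. Then $X^\an$ has a basis of contractible open sets, and it is an ANR.
\end{theorem}

\begin{proof}
The statement is local, so we may assume that $X$ is projective. By Fact \ref{anr} it suffices to find a weakly contractible open neighbourhood of a point $x$ inside a given open neighbourhood $\Omega$. If $x\notin X_0$ this is Corollary \ref{branch}.

Let $x\in X_0$, and take $g=\gamma\circ\tau_m$ from Lemma \ref{basis}. For $s>0$, $0<\delta<1$ and a finite set of places $S$, consider the open neighbourhood
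\[
U=\{g<s\}\setminus\bigcup_{v\in S}\{y\in X_v:\e(y)\geq\delta\}
\]
of $x$. The closures of these sets form a directed family whose intersection is $X_0\cap\{g=0\}\subset\Omega$. By compactness we may assume that $U\subset\Omega$.

Enlarge $S$ so that it contains the places excluded by Proposition \ref{good} for $\tau_m$. Decrease $s$ so that $U_0$ is contractible and $s$ avoids the finite set of Theorem \ref{collar}(3) for each $v\in S$. Then decrease $\delta$ so that the conclusion of Theorem \ref{collar}(3) holds for each $v\in S$. Now $U_0\subset U_v$ is a weak equivalence at every place. By Lemma \ref{all} so is $U_0\subset U$, and $U$ is weakly contractible.
\end{proof}

\section{The homotopy type}

\begin{theorem}\label{global}
Let $X$ be a separated scheme of finite type over $\OO$.
\begin{enumerate}
\item $X^\an$ has the homotopy type of a finite simplicial complex.
\item If $X$ is quasi-projective, there is a finite set $S$ of finite places such that $X_0\cup\bigcup_{v\in S}X_v$ is a strong deformation retract of $X^\an$.
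\item If $X$ is projective, then $X^\an$ is homotopy equivalent to the double mapping cylinder of a diagram
\[
X_0\longleftarrow\coprod_{v\in S}X_{K_v}^\an\longrightarrow\coprod_{v\in S}X_{v,\infty}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Fact \ref{glue}(1) we may assume that $X$ is affine, with coordinates $T_1,\dots,T_n$. Put $\lambda(x)=\max\{1,\log\max_i|T_i(x)|\}$. Scaling $x$ by the exponents from $1$ down to $1/\lambda(x)$ is a deformation retraction onto the compact set $\{\lambda=1\}$. This set is a retract of an ANR, so Fact \ref{anr}(3) applies.

(2) Let $\overline X$ be a projective closure of $X$. Then $X^\an=\tau_m^{-1}(O)\subset\overline X^\an$ for some $m$ and some open $O$. By Proposition \ref{good}, the inclusion $X_0\subset X_v$ is a weak equivalence for almost all $v$. It is one for every archimedean $v$ by Theorem \ref{hybrid}(2), since then $X_v=X_K^\hyb$. Now use Lemma \ref{all} and Fact \ref{anr}(2),(4).

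(3) Cover the space in (2) by two open sets, the complement of the end fibers and the complement of $X_0$. By the product structure and Theorem \ref{collar}(1), the first deformation retracts onto $X_0$ and the second onto $\coprod_{v\in S}X_{v,\infty}$. Their intersection is $\coprod_{v\in S}L_v\times(0,\infty)$. We conclude by Fact \ref{glue}(1).
\end{proof}

\begin{theorem}\label{smooth}
Let $X$ be a non-empty connected separated scheme, smooth and of finite type over $\OO$. Then $X^\an$ is contractible.
\end{theorem}

\begin{proof}
The scheme $X$ is irreducible. So all intersections in a finite cover by non-empty affine open sets are non-empty, connected and affine. By Fact \ref{glue}(1) we may therefore assume that $X$ is affine, with coordinates $T_1,\dots,T_n$.

Let $v$ be finite. By Lemma \ref{inflate}, with $D$ empty, the compact set $X_v^\circ=X_v\cap\{\max_i|T_i|\leq1\}$ is contractible. By Fact \ref{anr}(5), some neighbourhood of it is null-homotopic in $X_v$. Scaling carries every compact subset of $X_v$ into this neighbourhood. So $X_v$ is weakly contractible. The same argument applies to $X_0$, because the contraction preserves $X_0\cap X_v^\circ$.

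Thus $X_0\subset X_v$ is a weak equivalence at all finite places. It is one at the archimedean places by Theorem \ref{hybrid}(2). Lemma \ref{all}, applied in a projective closure, shows that $X^\an$ is weakly contractible. It is an ANR by Theorem \ref{local}, so it is contractible.
\end{proof}

\begin{example}
Smoothness of the generic fiber is not enough. Take an elliptic curve over $\mathbb Q$ with split multiplicative reduction at $p$. Let $X$ be a non-minimal projective Weierstrass model over $\Z$ whose fiber at $p$ is $y^2=x^3$. Then $X_0$ and $X_{p,\infty}$ are contractible, while $X_{\mathbb Q_p}^\an$ is a Tate curve and has the homotopy type of a circle \cite[Chapter 4]{Be:90}. The proof of Theorem \ref{global} allows us to include $p$ in $S$. So, up to homotopy, $X^\an$ has a $2$-sphere as a wedge summand.
\end{example}

The following was proved for the affine line in \cite{LeSt:19}.

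\begin{corollary}
For every $n$, the Berkovich spaces $\mathbb A^{n,\an}_\OO$ and $\PP^{n,\an}_\OO$ are contractible and have a basis of contractible open sets.
\end{corollary}

\end{document}
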